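\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newenvironment{example}{\smallskip\noindent{\bf Example\/}.}{\smallskip\par}
\newenvironment{examples}{\smallskip\noindent{\bf Examples\/}.}{\smallskip\par}
\newenvironment{remarks}{\smallskip\noindent{\bf Remarks\/}.}{\smallskip\par}
\newenvironment{proof}{\noindent{\em Proof\/}.}{{ $\Box$}\smallskip\par}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\OO}{{\cal O}}
\newcommand{\MM}{{\cal M}}
\newcommand{\WW}{{\cal W}}
\newcommand{\TT}{{\cal T}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\mm}{{\underline m}}
\newcommand{\reg}{{\rm reg}}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
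\DeclareMathOperator{\Sing}{Sing}

\title{On the index of singularities with large minimal log discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
V.~V.~Shokurov conjectured that an $n$-dimensional $\QQ$-Gorenstein
singularity with minimal log discrepancy $n-1$ is Gorenstein. We prove this
for complex varieties of any dimension. More precisely, a singularity of index
$r\ge2$ has minimal log discrepancy at most $n-2+\lceil r/2\rceil/r$. This
gives the list of all minimal log discrepancies greater than $n-3/2$ and shows
that each of them determines the index. We also prove sharp purity and
factoriality theorems for log terminal singularities in terms of the minimal
log discrepancy. The proofs compare arcs on the singularity with annuli in its
smooth part.
\end{abstract}

\section*{Introduction}
Let $x$ be a closed point of a normal complex algebraic variety $X$ of
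dimension $n\ge2$ whose canonical divisor $K_X$ is $\QQ$-Cartier. The
{\em index} of $(X,x)$ is the least $r\ge1$ such that $rK_X$ is Cartier at $x$.
The log discrepancy of a prime divisor $E$ on a resolution $f:Y\to X$ is the
number $1+\ord_E(K_Y-f^*K_X)$. The infimum of these numbers over all $f$ and
all $E$ with $f(E)=\{x\}$ is the {\em minimal log discrepancy} $\mld_xX$. It is
either $-\infty$ or a non-negative multiple of $1/r$, and it equals $n$ at a
smooth point. We use the terms klt, plt, dlt and log canonical as in
\cite{KM}.

In 1988 Shokurov \cite[Problem~5]{Sh} conjectured that $\mld_xX\le n$, that
equality characterizes smooth points, and that a point with $\mld_xX=n-1$ is
Gorenstein. Proofs of the inequality, as a consequence of the lower
semicontinuity of minimal log discrepancies, have recently been given by
A.~Landi \cite{La} and announced by J.~Liu \cite{Liu}. For isolated cone
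singularities it had been obtained by C.~Li and Z.~Zhou \cite{LZ} with the
help of orbifold rational curves. The third statement is known as the
{\em Gorensteinness conjecture} \cite[Conjecture~4.1(3)]{NS1}. For surfaces it
is classical, and for threefolds it follows from the work of Y.~Kawamata
\cite{Ka}, which relies on the classification of terminal singularities.
Y.~Nakamura and K.~Shibata \cite{NS1} proved it for quotient and for toric
singularities. It is a case of Shokurov's index conjecture, which predicts a
bound for $r$ in terms of $n$ and $\mld_xX$. Without a klt assumption the
latter conjecture fails for the value $n-2$ \cite{NS2}.

Here we prove the Gorensteinness conjecture in all dimensions. We show that
$$
\mld_xX\le n-2+\frac{\lceil r/2\rceil}{r}\qquad\mbox{if } r\ge2
$$
(Theorem~\ref{Thm4}). The singularity need not be isolated or klt. It follows
that the minimal log discrepancies greater than $n-3/2$ and the corresponding
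indices are exactly the following ones:
$$
\begin{array}{c|cccccc}
\mld_xX & n & n-1 & n-\frac43 & n-\frac75 & \cdots & n-\frac32+\frac1{2r}\\[1mm]
\hline
\mbox{index} & 1 & 1 & 3 & 5 & \cdots & r \mbox{ (odd)}
\end{array}
$$
In particular the index conjecture and the ascending chain condition hold in
this range.

The same method gives two statements without a restriction on the range. Let
$X$ be klt and $d=n-\mld_xX$. A finite normal covering of $X$ which is \'etale
outside a subset of codimension greater than $\max(1,2d)$ is \'etale over $x$.
A Weil divisor which is Cartier outside a subset of codimension greater than
$2d+1$ is Cartier at $x$ (Theorem~\ref{Thm3}). Both bounds are sharp. For $d=1$
they are the bounds in A.~Grothendieck's theorems on complete intersections
\cite{Gr}.

All this is derived from one inequality for pairs of arcs
(Theorem~\ref{Thm2}). To prove it, we let annuli in the smooth part $X_\reg$
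degenerate to two discs meeting at $x$ and count parameters, in the spirit of
S.~Mori's bend and break \cite{Mo}. The construction of the annuli uses the
minimal model program \cite{BCHM} and a recent theorem of Z.~Xu \cite{Xu} on
rational curves on singular Fano varieties. We do not use the semicontinuity
of minimal log discrepancies.

\section{Deformations of arcs into the smooth part}
In this section $X$ is a klt variety embedded as a closed subvariety of an
affine space. We fix a finite surjective map $\pi:X\to\CC^n$ and a polynomial
$\delta\ne0$ on $\CC^n$ such that $\pi$ is \'etale over $\{\delta\ne0\}$. We
also write $\delta$ for $\delta\circ\pi$. This function vanishes on $\Sing X$.

An {\em arc} is a holomorphic germ $\gamma:(\CC,0)\to X$, and $\gamma(0)$ is its
{\em centre}. A {\em disc} is a map holomorphic near a closed disc in $\CC$. We
only consider arcs and discs on which $\delta$ does not vanish identically. We
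call an arc {\em movable} if, on some closed disc around the origin, it is a
uniform limit of discs with values in $X_\reg$. This property does not depend
on the choice of the parameter.

\begin{theorem}\label{Thm1}
There exists $N\ge1$ such that, for every arc $\gamma$ on $X$, the arc
$\gamma(t^N)$ is movable.
\end{theorem}

\begin{remarks}
{\bf 1.} Deformations of this kind are called sideways deformations in
\cite{JK}. Families of arcs were studied as families of holomorphic discs in
\cite{FP,KN}.\newline
{\bf 2.} We shall use the following result \cite[Theorem~1.1]{Xu}: {\em the
smooth part of a klt Fano variety contains a free rational curve}, i.e., there
is a non-constant map from $\PP^1$ to it such that the pull-back of the tangent
bundle is globally generated. The idea of carrying general curves through the
steps of a minimal model program is also taken from \cite{Xu}. Rational curves
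on an exceptional divisor were used to deform arcs in \cite{IK}.
\end{remarks}

\begin{example}
On the surface $xy=z^2$ the arc $\gamma(t)=(t,t,t)$ is not movable, since it
maps a small circle to a loop which is not contractible in $X_\reg$. The arc
$\gamma(t^2)$ is the limit of the discs $(t^2,(t+s)^2,t(t+s))$, which avoid the
origin for $s\ne0$.
\end{example}

The first lemma allows us to combine local deformations. It is a variant of
Tougeron's implicit function theorem \cite{To}.

\begin{lemma}\label{Lemma1}
Let $C\subset\CC$ be a closed disc or annulus and let $\phi$ be a map to $X$
holomorphic near $C$. Suppose that $\delta\circ\phi$ has $\mu$ zeros in $C$,
counted with multiplicities, none of them on $\partial C$, and that the germs
of $\phi$ at these zeros are movable. Then $\phi$ is a uniform limit of
holomorphic maps $\phi_\nu:C\to X_\reg$ such that $\pi\phi_\nu-\pi\phi$ is a
polynomial map of degree less than $2\mu$.
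\end{lemma}

\begin{proof}
For $a$ in a relatively compact open subset of $X$ and for small $y\in\CC^n$,
one has $\delta(\pi(a)+\delta(a)^2y)=\delta(a)(1+O(y))$. By lifting paths we
get, for $\delta(a)\ne0$, a holomorphic map $\Theta(a,y)$ to
$X\cap\{\delta\ne0\}$ with
$$
\pi\Theta(a,y)=\pi(a)+\delta(a)^2y,\qquad \Theta(a,0)=a.
$$
It is bounded because $\pi$ is finite, and it extends across $\delta(a)=0$
because $X$ is normal. If $\delta(a)=0$, then $\Theta(a,y)$ stays in a finite
fibre of $\pi$ and hence equals $a$. Thus $\Theta(a,y)\in X_\reg$ whenever
$a\in X_\reg$.

Let $\Delta\subset C$ be a union of small disjoint closed discs around the
zeros of $\delta\circ\phi$, on which $\phi$ is a uniform limit of maps
$\psi_\nu:\Delta\to X_\reg$. For large $\nu$ the function $\delta\circ\psi_\nu$
has $\mu$ zeros, and they tend to those of $\delta\circ\phi$. Let $p_\nu$ be
the polynomial map of degree less than $2\mu$ for which
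$$
y_\nu=\frac{\pi\phi+p_\nu-\pi\psi_\nu}{(\delta\circ\psi_\nu)^2}
$$
is holomorphic on $\Delta$. Hermite's integral formula for the interpolation
polynomial shows that $p_\nu\to0$. Then $y_\nu\to0$ by the maximum principle.
The map $\Theta(\psi_\nu,y_\nu)$ is a lifting of $\pi\phi+p_\nu$ over $\Delta$
which is close to $\phi$ and has values in $X_\reg$. Over the closure of
$C\setminus\Delta$ there is a unique lifting close to $\phi$, since $\pi$ is
\'etale there. By uniqueness the two liftings glue to the required map.
\end{proof}

Lemma~\ref{Lemma1} has the following consequence.
\begin{quote}
$(*)$ An arc is movable if, on some closed disc, it is a uniform limit of discs
all of whose germs are movable.
\end{quote}

Let $U=\CC^2\setminus\{0\}$, with coordinates $(t,s)$. By a {\em plane of degree
$k\ge1$} in a variety $Q$ with a $\CC^*$-action we mean a morphism
$\Phi:U\to Q_\reg$ with $\Phi(\lambda t,\lambda s)=\lambda^k\cdot\Phi(t,s)$. The
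equivariant bundle $\Phi^*T_Q$ descends to a bundle $\TT$ on $\PP^1$. The plane
is {\em free} if $\TT$ is globally generated. Note that on $\PP^1$ extensions
and quotients of globally generated bundles are globally generated.

\begin{lemma}\label{Lemma2}
Let $Q=\Spec\bigoplus_{m\ge0}R_m$, $R_0=\CC$, be a klt variety of dimension at
least $2$ on which $\CC^*$ acts effectively. Then the set of the points
$\Phi(1,0)$, where $\Phi$ is a free plane, contains a dense open subset of $Q$.
\end{lemma}

\begin{proof}
Let $\overline Q=\Proj\OO(Q)[y]$ with $\deg y=1$. It is the union of $Q$ and of
the ample prime divisor $H=\{y=0\}$. The action on $Q\times\CC$ is free in
codimension one. Hence $\overline Q$ is locally a quotient of a slice of this
action by a finite group acting freely in codimension one, and so it is klt.

A Cartier multiple $lK_Q$ has a homogeneous generator. Write its weight as
$lb$. The variety $Q$ is equivariantly birational to a product $F\times\CC^*$,
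on which the generator has the form
$\lambda^{lb}\omega_F\otimes(d\lambda/\lambda)^{\otimes l}$. The divisor
$\lambda=0$ lies over the vertex and has log discrepancy $b$, so $b>0$. The
divisor $\lambda=\infty$ is $H$. Thus $K_{\overline Q}\sim_\QQ-(b+1)H$, and
$\overline Q$ is a klt Fano variety.

Let $Q^\circ\subset Q_\reg\times\CC$ consist of the points with trivial
stabilizer which do not lie over the vertex. It is a $\CC^*$-torsor over an
open subset of $\overline Q$ whose complement has codimension at least 2. Take a
free rational curve in $\overline Q_\reg$. Its general deformations are free,
lie in this open subset, and cover a dense open subset of $\overline Q$
\cite[II.3]{K1}. On such a curve the torsor is that of $\OO(-k)$, where $k>0$
since $H$ is ample. This gives a plane of degree $k$ in $Q^\circ$. It is free,
because its bundle $\TT$ is an extension of the pull-back of $T_{\overline Q}$
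by $\OO$. Its projection to $Q$ is free as well. After a linear change of
$(t,s)$, any given point of the curve outside $H$ is the image of $(1,0)$.
\end{proof}

\begin{lemma}\label{Lemma3}
Let $g:Y\to W$ be a projective birational morphism of normal varieties whose
exceptional set is a prime divisor $E$. Suppose that $W$ is klt, that $(Y,E)$
is plt, and that $-E$ is $\QQ$-Cartier and $g$-ample. Then there are $k\ge1$
and a dense open subset $E^\circ\subset E_\reg\cap Y_\reg$ with the following
property. If an arc $\alpha$ on $Y$ has its centre in $E^\circ$ and its order
of contact with $E$ is a (finite) multiple of $k$, then, on a small disc,
$g\circ\alpha$ is a uniform limit of discs in $W_\reg$.
\end{lemma}

\begin{proof}
We first degenerate $W$ to a family of cones; cf.\ \cite{LX}. We may assume
that $W$ is affine and that $\OO(lK_W)$ has a generator $\omega$. Write
$K_Y+E=g^*K_W+aE$, where $a>0$. Put
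$$
\fa_m=\{h\in\OO(W):\ord_Eh\ge m\},\qquad
{\cal R}=\bigoplus_{m\in\ZZ}\fa_mz^{-m},\qquad \WW=\Spec{\cal R},
$$
with $\deg z=-1$. The ring $\cal R$ is normal, and it is finitely generated
since $-E$ is $g$-ample. One has $\WW\cap\{z\ne0\}=W\times\CC^*$. The Cartier
divisor $W_0=\{z=0\}=\Spec\bigoplus_{m\ge0}\fa_m/\fa_{m+1}$ is integral. Its
valuation is the monomial valuation on $Y\times\CC$ with weights $(1,1)$ along
$E\times\CC$ and $Y\times0$. Therefore
$z^{-la}\omega\otimes(dz/z)^{\otimes l}$ generates $\OO(l(K_\WW+W_0))$.

A divisorial valuation $v$ with a centre on $\WW$ has a centre on $Y\times\CC$.
It satisfies $v(E)\ge v(z)$, since $\fa_m\OO_Y=\OO_Y(-mE)$ for sufficiently
divisible $m$. Its log discrepancy for the pair $(\WW,W_0)$ equals
$$
A'(v)+a\,(v(E)-v(z)),
$$
where $A'(v)\ge0$ is the log discrepancy for
$(Y\times\CC,E\times\CC+Y\times0)$. As $(Y,E)$ is plt, $A'(v)$ vanishes only
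for valuations which are monomial along these two divisors. So the sum is
positive unless $v=\ord_{W_0}$. Hence $(\WW,W_0)$ is plt, and $W_0$ is normal
and klt \cite[5.50, 5.51]{KM}.

A general fibre $Q$ of $W_0\to\Spec(\fa_0/\fa_1)=g(E)$ satisfies the
assumptions of Lemma~\ref{Lemma2}. The action is effective because $\OO(W)$
contains functions whose orders along $E$ differ by one. The map
$W_0\to g(E)$ is smooth along $Q_\reg$, so a free plane in $Q$ is free in
$W_0$. Let $\Omega_k\subset W_0$ be the set of the points $\Phi_0(1,0)$ for free
planes $\Phi_0$ of degree $k$. It is $\CC^*$-invariant. It is constructible,
since planes of degree $k$ are given by tuples of binary forms of fixed
degrees. By Lemma~\ref{Lemma2} and since $\CC$ is uncountable, some $\Omega_k$
is dense. Then it contains the set where the initial form of some non-zero
function $h_0\in\OO(W)$ does not vanish. Let $E^\circ$ consist of the points of
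$E_\reg\cap Y_\reg$ which lie on no other component of the divisor of $h_0$.

Let $\alpha$ be as in the statement. The substitution $(t^d,s^d)$ shows that
$\Omega_k\subset\Omega_{kd}$, so we may assume that the order of contact equals
$k$. Consider the homomorphism
$$
\widehat\alpha:{\cal R}\to\CC[t][[\zeta]],\qquad
hz^{-m}\mapsto\zeta^{-km}h(g\alpha(\zeta t)).
$$
It sends $z$ to $\zeta^k$, and it multiplies degrees by $k$ if $\deg t=1$ and
$\deg\zeta=-1$. For $(t,\zeta)=(1,0)$ it defines a point of $W_0$ at which the
initial form of $h_0$ does not vanish. Choose a free plane $\Phi_0$ of degree
$k$ which maps $(1,0)$ to this point.

We extend $\Phi_0$, order by order in $\zeta$, to an equivariant formal family
of maps $U\to\WW$ with $z=\zeta^k$ which coincides with $\widehat\alpha$ for
$s=0$. Suppose that this is done modulo $\zeta^j$, $j\ge1$. Together with
$\widehat\alpha$ it prescribes the map modulo $(s\zeta^j,\zeta^{j+1})$. The
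morphism $z:\WW\to\CC$ is smooth along $\Phi_0(U)$. So the obstruction to an
extension modulo $\zeta^{j+1}$ lies in
$$
H^1(U,s\zeta^j\,\Phi_0^*T_{W_0})^{\CC^*}=H^1(\PP^1,\TT(j-1))=0.
$$
The extensions form an affine space, on which $\CC^*$ has a fixed point. This
completes the step.

In the limit we obtain a homomorphism ${\cal R}\to\CC[t,s][[\zeta]]$ which
sends $hz^{-m}$ to a series $\sum_{j\ge0}\zeta^jF_{km+j}(t,s)$ with forms $F_i$
of degree $i$. Putting $\zeta=1$ we get a formal map $\Phi(t,s)$ to $W$ with
$\Phi(t,0)=g\alpha(t)$. For $h\in\fa_m$, the series $h\circ\Phi$ has order at
least $km$, and its term of degree $km$ is $(hz^{-m})\circ\Phi_0$.

Let $J$ be the ideal of $\Sing W$. The ideal $\bigoplus(J\cap\fa_m)z^{-m}$
defines the closure of $\Sing W\times\CC^*$ in $\WW$. This closure does not
meet $\Phi_0(U)$, along which $\WW$ is smooth. Hence the initial forms of the
elements of the ideal $\Phi^*J$ have no common zero in $U$. It follows that
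$\Phi^*J\supset(t,s)^c$ for some $c$. By Artin's approximation theorem
\cite{Ar}, there is a convergent map to $W$ of the form
$g\alpha(t)+s\psi(t,s)$ which agrees with $\Phi$ modulo $(t,s)^{c+1}$. By
Nakayama's lemma the inclusion holds for this map too. For small $s\ne0$ it
gives the required discs.
\end{proof}

\noindent{\em Proof of Theorem~\ref{Thm1}.}
Let $Y_0\to X$ be a projective log resolution which is an isomorphism over
$\{\delta\ne0\}$, and let $B_0$ be its reduced exceptional divisor. Since $X$ is
klt, $K_{Y_0}+B_0$ is $\QQ$-linearly equivalent over $X$ to an effective
divisor $F$ with support $B_0$. For small $\varepsilon>0$, the minimal model
program with scaling over $X$ for the klt pair $(Y_0,B_0-\varepsilon F)$
terminates \cite[Corollary~1.4.2]{BCHM}. Its steps are also steps for
$(Y_0,B_0)$. We obtain flips and divisorial contractions
$$
(Y_0,B_0)\dashrightarrow(Y_1,B_1)\dashrightarrow\cdots\dashrightarrow(Y_q,B_q)
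$$
of $\QQ$-factorial dlt pairs. By the negativity lemma $B_q=0$, i.e.,
$Y_q\to X$ contracts no divisor.

We call an arc on $Y_i$ {\em $N$-divisible} if $(Y_i,B_i)$ has simple normal
crossings at its centre and its orders of contact with all components of $B_i$
are divisible by $N$. We prove by descending induction that, for some $N_i$,
every $N_i$-divisible arc on $Y_i$ has a movable image in $X$. The theorem
follows with $N=N_0$.

A general small translate of a disc in $\CC^n$ avoids a given analytic subset
of codimension at least 2. In suitable coordinates an $N$-divisible arc lifts
along the map $(w_1^N,\ldots,w_c^N,w_{c+1},\ldots,w_n)$ ramified over $B_i$.
Translating the lifting, we see that the arc is a limit of discs which have
$N$-divisible germs and avoid a given subvariety of codimension at least 2. By
$(*)$ it is therefore enough to consider arcs with centre outside such a
subvariety. This proves the statement for $i=q$. It also gives the induction
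step for a flip, with $N_i=N_{i+1}$.

Let $Y_i\to Y_{i+1}$ contract a component $E$ of $B_i$. We shall take for $N_i$
a multiple of $N'=N_{i+1}$, so only arcs with centre at a general point of $E$
remain to be treated. Replace $Y_{i+1}$ by an affine open subset which meets
the image of $E$ and on which a multiple $mB_{i+1}$ is the divisor of a
function $h$. Let $W$ and $Y$ be the normalizations of $Y_{i+1}$ and $Y_i$ in
the field obtained by adjoining a root of $h$ of order $mN'$. In codimension
one, $W\to Y_{i+1}$ is ramified only along $B_{i+1}$, with index $N'$. Let
$\widetilde E\subset Y$ be the reduced preimage of $E$. Then $K_W$ and
$K_Y+\widetilde E$ are the pull-backs of
$$
K_{Y_{i+1}}+(1-1/N')B_{i+1}\quad\mbox{and}\quad K_{Y_i}+E+(1-1/N')(B_i-E).
$$
Hence $W$ is klt and $(Y,\widetilde E)$ is plt \cite[5.20]{KM}. The components
of $\widetilde E$ are disjoint. So are their images in $W$, because the fibres
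of $Y\to W$ are connected. Thus Lemma~\ref{Lemma3} applies near the image of one
component and gives a number $k$.

Let $d$ be the ramification index over $E$, and put $N_i=N'dk$. An
$N_i$-divisible arc with centre at a general point of $E$ lifts to an arc
$\alpha$ as in Lemma~\ref{Lemma3}. The image of $\alpha$ in $W$ is a limit of
discs in $W_\reg$. By translation, each germ of such a disc is a limit of discs
in $W_\reg$ lying over the simple normal crossing locus of
$(Y_{i+1},B_{i+1})$. The germs of the latter discs have $N'$-divisible images in
$Y_{i+1}$. The induction hypothesis and two applications of $(*)$ finish the
proof. $\Box$

\section{Degenerations of annuli}
Let $x$ be a klt point of index $r$. We shrink $X$ so that it is affine and klt
and $\OO(rK_X)$ has a generator $\omega$. We choose $\pi=(x_1,\ldots,x_n)$ and
$\delta$ as above, with $\delta(x)=0$. The function
$$
\rho=(dx_1\wedge\ldots\wedge dx_n)^{\otimes r}/\omega
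$$
is regular on $X$ and has no zeros outside $\{\delta=0\}$. On $X_\reg$ it is
locally, up to a unit, the $r$-th power of the Jacobian of $\pi$.

Let $f:Y\to X$ be a resolution which is an isomorphism over $\{\delta\ne0\}$,
such that $f^{-1}\{\delta=0\}=\bigcup E_i$ is a simple normal crossing divisor
and $f^{-1}(x)$ is a union of some of its components. Let $a_i>0$ be the log
discrepancy of $E_i$, and let $b_i$ be the order of the Jacobian of
$\pi\circ f$ along $E_i$. For an arc $\gamma$, let $\mm(\gamma)=(m_i)$ be the
orders of contact of its lifting to $Y$ with the divisors $E_i$, and put
$$
A(\gamma)=\sum_im_ia_i.
$$
If the centre of $\gamma$ is $x$, then $A(\gamma)\ge\mld_xX$. Since
$\ord_{E_i}\rho=r(b_i+1-a_i)$, one has
\begin{equation}\label{eq1}
\sum_im_i(b_i+1)=A(\gamma)+\frac1r\ord_\gamma\rho .
\end{equation}
The {\em loop} of $\gamma$ is its restriction to a small circle around the
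origin.

\begin{theorem}\label{Thm2}
Let $\gamma$ be an arc with centre $x$. Let $Z$ be either $X$ or a closed subset
of $\Sing X$ such that the loop of $\gamma$ is not contractible in
$X\setminus Z$. Then there are arcs $\gamma^+$ and $\gamma^-$ with centre $x$
such that
$$
A(\gamma^+)+A(\gamma^-)\le n+\dim Z,\qquad
A(\gamma^\pm)\equiv\pm A(\gamma)\pmod\ZZ.
$$
\end{theorem}

\begin{remarks}
{\bf 1.} For a quotient $\CC^n/G$ this corresponds to the identity
${\rm age}(g)+{\rm age}(g^{-1})=n+\dim{\rm Fix}(g)$, where the exponents of the
eigenvalues of $g$ are taken in $(0,1]$.\newline
{\bf 2.} The space $\MM$ below is an analogue, for nodal curves, of the
finite-dimensional models of arc spaces from \cite{GK,Dr}. The description of
minimal log discrepancies by codimensions of sets of jets is due to
\cite{EMY}.
\end{remarks}

Choose $N\ge2$, divisible by $r$, such that $\gamma(t^N)$ is movable. Take
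$0<\varepsilon<1$ such that $\gamma$ is defined for $|t|\le2\varepsilon$ and
$\delta\circ\gamma$ has no zero there except $t=0$. For small $s$ let
$$
C_s=\{(u,v):uv=s^N,\ |u|\le\varepsilon,\ |v|\le\varepsilon\},\qquad
\tau_s=u+\sum_{j=1}^N\binom Njs^{N-j}v^{j-1},
$$
and let $\phi_s=\gamma\circ\tau_s:C_s\to X$. The curve $C_0$ consists of two
discs, on which $\phi_0$ equals $\gamma(u)$ and $\gamma(v^{N-1})$. For $s\ne0$
the curve $C_s$ is an annulus and $\tau_s=(v+s)^N/v$. In this case
$\delta\circ\phi_s$ vanishes only at $v=-s$. The germ of $\phi_s$ at this point
is $\gamma(t^N)$ for a suitable parameter $t$, so it is movable. Put
$$
\mu=N\ord_\gamma\delta,\qquad e=\frac Nr\ord_\gamma\rho,\qquad
k=2\mu\,(1+\max_ib_i).
$$

Let $P$ be the vector space of maps to $\CC^n$ whose components are linear
combinations of $1$, $u^j$ and $v^j$ with $1\le j\le(k+1)(\mu+1)$. We consider
points $(s,p)$ in a small neighbourhood of the origin in $\CC\times P$. Near the
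two boundary circles of $C_s$, the map $\pi\phi_s+p$ has a unique lifting to $X$
close to $\phi_s$, and this lifting depends holomorphically on $(s,p)$. Let
$\MM$ be the set of the points $(s,p)$ for which it extends to a holomorphic map
$\phi_{s,p}:C_s\to X$.

The set $\MM$ is analytic. Indeed, let $\sum\alpha_ju^j$ and $\sum\beta_jv^j$ be
the Laurent series of an affine coordinate of the lifting on the two circles.
They come from a function on $C_s$ if and only if
$\alpha_{-j}=s^{Nj}\beta_j$ and $\beta_{-j}=s^{Nj}\alpha_j$ for all $j\ge0$. This
function is then $\alpha_0+\sum_{j>0}(\alpha_ju^j+\beta_jv^j)$, so it depends
holomorphically on $(s,p)$. By the identity theorem the extended map has values
in $X$ and lifts $\pi\phi_s+p$.

By the argument principle, $\delta\circ\phi_{s,p}$ has $\mu$ zeros and
$\rho\circ\phi_{s,p}$ has $re$ zeros. For $s=0$ we count the zeros on each of the
two discs and add the results. Let $\MM^\circ\subset\MM$ be given by the
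conditions $s\ne0$ and $\phi_{s,p}(C_s)\subset X_\reg$. Its complement in $\MM$
is analytic, because the preimage of $\Sing X$ in the family of curves is
finite over $\MM$.

\begin{lemma}\label{Lemma4}
The germ $(\MM,0)$ has an irreducible component $\MM'$ of dimension at least
$1+\dim P-e$ in which $\MM^\circ\cap\MM'$ is dense.
\end{lemma}

\begin{proof}
Choose a representative all of whose components represent components of the
germ. Lemma~\ref{Lemma1}, applied to $\phi_s$ with small $s\ne0$ and with the
coordinate $u$, gives a point $(s,p)\in\MM^\circ$ of this representative. It is
enough to show that $\MM$ has codimension at most $e$ at this point.

Around the zeros of $\delta\circ\phi_{s,p}$ choose small closed discs $\Delta_j$
in the $u$-plane which are mapped to coordinate charts of $X_\reg$. Let
${\cal B}_j$ be the Banach space of continuous maps $\Delta_j\to\CC^n$ which are
holomorphic in the interior. In these charts, $\psi\mapsto\pi\circ\psi$ is a
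holomorphic map from a neighbourhood of $\phi_{s,p}$ in ${\cal B}_j$ to
${\cal B}_j$. Its derivative is multiplication by the Jacobi matrix of $\pi$
along $\phi_{s,p}$. It is injective, and the dimension $e_j$ of its cokernel is
the number of zeros of the determinant. Thus $\sum e_j=e$. By the inverse
function theorem, the image of a small neighbourhood of $\phi_{s,p}$ is a
submanifold given by $e_j$ equations.

Substituting $(\pi\phi_{s'}+p')|_{\Delta_j}$ into these equations, we get $e$
holomorphic equations for $(s',p')$ near $(s,p)$. For a solution, the map
$\pi\phi_{s'}+p'$ has liftings close to $\phi_{s,p}$ over all $\Delta_j$. They
glue with the unique such lifting over the rest of $C_{s'}$. So all solutions
belong to $\MM$.
\end{proof}

For $(0,p)\in\MM'$, let $\gamma^+$ and $\gamma^-$ be the germs of $\phi_{0,p}$ at
the node on the $u$-disc and on the $v$-disc. Let $\gamma_1,\ldots,\gamma_l$ be
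its germs at the other zeros of $\delta\circ\phi_{0,p}$.

\begin{lemma}\label{Lemma5}
One has $A(\gamma_j)\ge1$ and $A(\gamma^\pm)\equiv\pm A(\gamma)\pmod\ZZ$. The
common centre of $\gamma^+$ and $\gamma^-$ lies in $Z$.
\end{lemma}

\begin{proof}
The point $(0,p)$ is a limit of points of $\MM^\circ$. Away from the node the
family $C_s$ is locally trivial, so the arcs $\gamma_j$ are movable. On a disc
in $X_\reg$ all zeros of $\rho$ have multiplicities divisible by $r$. Hence $r$
divides $\ord_{\gamma_j}\rho$, and by (\ref{eq1}) the positive number
$A(\gamma_j)$ is an integer. The numbers of zeros of $\rho$ on the two discs of
$C_0$ are $\ord_\gamma\rho$ and $(N-1)\ord_\gamma\rho$. Therefore
$\ord_{\gamma^\pm}\rho\equiv\pm\ord_\gamma\rho\pmod r$, and (\ref{eq1}) gives the
congruences.

Let $Z\subset\Sing X$, and suppose that the centre of $\gamma^+$ is not in $Z$.
The loops of the movable arcs $\gamma_j$ are contractible in $X_\reg$. Hence the
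boundary of the $u$-disc is mapped to a loop which is contractible in
$X\setminus Z$. Since $p$ is small, this loop is homotopic in $X\setminus Z$ to
the loop of $\gamma$. This contradicts the assumption on $Z$.
\end{proof}

The next statement is standard; cf.\ \cite[Lemma~3.4]{DL}. A $k$-jet is an arc
taken modulo $t^{k+1}$.

\begin{lemma}\label{Lemma6}
Let $\mm=(m_i)$ satisfy $\sum m_i\le\mu$. Let $J(\mm)$ be the image under
$\pi\circ f$ of the set of $k$-jets on $Y$ with orders of contact $\mm$. Then
$J(\mm)$ is a constructible set of codimension at least $\sum m_i(b_i+1)$ in the
space of $k$-jets on $\CC^n$.
\end{lemma}

\begin{proof}
The set of jets on $Y$ is empty or locally closed of codimension $\sum m_i$. Let
$\beta$ be such a jet, written in local coordinates. Along $\beta$, the
determinant of the Jacobi matrix of $\pi\circ f$ has order
$\kappa=\sum m_ib_i\le k/2-\mu$. By the Smith normal form, the kernel of this
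matrix modulo $t^{k+1}$ has dimension $\kappa$ and consists of vectors $\xi$
divisible by $t^{k+1-\kappa}$. Since $k+1-\kappa>\mu$ and
$2(k+1-\kappa)\ge k+1$, the jets $\beta+\xi$ have the same orders of contact and
the same image as $\beta$. So all fibres have dimension at least $\kappa$.
\end{proof}

\noindent{\em Proof of Theorem~\ref{Thm2}.}
Let $\Sigma$ be the set of the points $(0,p)\in\MM'$ for which the node is mapped
to $x$. It contains the origin. By Lemma~\ref{Lemma5} it is a fibre of a
holomorphic map $\MM'\cap\{s=0\}\to Z$. Therefore Lemma~\ref{Lemma4} gives
\begin{equation}\label{eq2}
\dim\Sigma\ge\dim P-e-\dim Z.
\end{equation}

The {\em type} of a point of $\Sigma$ consists of the number $l$, the
distribution of the $l$ zeros between the two discs, and the vectors
$\mm(\gamma^\pm)$ and $\mm(\gamma_j)$. The sum of all their entries is at most
$\mu$, so there are finitely many types. Fix one of them. To $p\in P$ and to
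distinct non-singular points $t_1,\ldots,t_l$ on the prescribed discs of $C_0$
we assign the $k$-jets of $\pi\phi_0+p$ at these points and on the two branches
at the node. By Hermite interpolation this is a submersion onto the subspace on
which the two jets at the node have the same constant term. This subspace has
codimension $n$. It contains
$$
J(\mm(\gamma^+))\times J(\mm(\gamma^-))\times\prod_jJ(\mm(\gamma_j)),
$$
since all jets in the first two factors have constant term $\pi(x)$. By
Lemma~\ref{Lemma6} and (\ref{eq1}), the codimension of this product in the
subspace is at least $A(\gamma^+)+A(\gamma^-)+\sum_jA(\gamma_j)+e-n$. Hence its
preimage is a finite union of manifolds of dimension at most
$$
\dim P+n-e-A(\gamma^+)-A(\gamma^-)-\sum_{j=1}^l(A(\gamma_j)-1).
$$
The projections of these preimages to $P$ cover $\Sigma$. So, for the type of
some point of $\Sigma$, the last number is at least $\dim\Sigma$. In view of
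(\ref{eq2}) and Lemma~\ref{Lemma5}, the arcs $\gamma^\pm$ of this point have the
required properties. $\Box$

\addvspace{3mm}

For $Z=X$ we recover the klt case of the bound from \cite{La}, which will be
needed in the last section.

\begin{corollary}\label{Cor1}
At a klt point one has $\mld_xX\le n$.
\end{corollary}

\section{Coverings and Weil divisors}

\begin{theorem}\label{Thm3}
Let $X$ be a klt variety of dimension $n$.

{\rm (i)} Let $V\to X$ be a finite surjective morphism from a normal variety
which is \'etale in codimension one. Let $Z\subset X$ be the set over which it is
not \'etale. Then $2\mld_xX\le n+\dim_xZ$ for every $x\in Z$.

{\rm (ii)} Let $Z\subset X$ be the set of points at which a given Weil divisor
$D$ is not Cartier. Then $2\mld_xX\le n+1+\dim_xZ$ for every $x\in Z$.
\end{theorem}

We shrink $X$ so that $\dim Z=\dim_xZ$ and use the notation of Section~2.

\begin{lemma}\label{Lemma7}
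Let $V\to X$ be a Galois covering as in {\rm (i)}, and let $g$ be an element of
the Galois group which fixes a point $y$ over $x$. Then there is an arc with
centre $x$ whose loop has monodromy $g$.
\end{lemma}

\begin{proof}
The variety $V$ is klt and hence has rational singularities. Take an
equivariant projective resolution $h:\widetilde V\to V$ such that the reduced
fibre $F$ over $y$ is a simple normal crossing divisor. The map
$H^i(F,\CC)\to H^i(F,\OO_F)$ is surjective by Hodge theory, and it factors
through the analytic stalk of $R^ih_*\OO_{\widetilde V}$. Hence
$H^i(F,\OO_F)=0$ for $i>0$; cf.\ \cite{Na}. Since $F$ is connected, the
Lefschetz number of $g$ on $H^*(F,\OO_F)$ equals 1. This number vanishes for an
automorphism of finite order without fixed points \cite{BFQ}. So $g$ has a fixed
point on $F$.

Let $d$ be the order of $g$. In suitable coordinates at the fixed point, $g$
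acts diagonally with eigenvalues $\exp(2\pi ic_j/d)$, $1\le c_j\le d$. Put
$\widetilde\gamma(w)=(\lambda_1w^{c_1},\ldots,\lambda_nw^{c_n})$ with general
small $\lambda_j$. Then
$\widetilde\gamma(\exp(2\pi i/d)w)=g\widetilde\gamma(w)$. The image of
$\widetilde\gamma$ in $X$ has the form $\gamma(w^d)$, and $\gamma$ is the
required arc.
\end{proof}

\noindent{\em Proof of Theorem~\ref{Thm3}.}
(i) Passing to the Galois closure does not change $Z$, and $Z\subset\Sing X$ by
the purity of the branch locus. A point over $x$ has a non-trivial stabilizer.
Lemma~\ref{Lemma7} gives an arc whose loop is not contractible in
$X\setminus Z$, and Theorem~\ref{Thm2} applies.

(ii) If $D$ is $\QQ$-Cartier at $x$, we apply (i) to its local index one cover.
Suppose that it is not. The algebra $\bigoplus_{m\in\ZZ}H^0(X,\OO(mD))z^m$ is
finitely generated, because a small $\QQ$-factorialization of $X$ is a relative
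Mori dream space \cite[Corollaries~1.3.2, 1.4.3]{BCHM}. It is the ring of
functions on a $\CC^*$-torsor over $X_\reg$. So its spectrum $W$ is a normal
variety of dimension $n+1$, and the complement of the torsor in $W$ has
codimension at least 2.

The form $\omega\otimes(dz/z)^{\otimes r}$ generates $\OO(rK_W)$. On the
birational model $Y\times\PP^1$, its divisor is $r$ times
$\sum(a_i-1)E_i-\{z=0\}-\{z=\infty\}$. A reduced normal crossing divisor is log
canonical. Therefore a divisor $F$ over $W$ has log discrepancy at least
$\sum a_i\ord_FE_i$. This number is positive if $F$ lies over $\Sing X$, and it
is at least $\mld_xX$ if $F$ lies over $x$. Thus $W$ is klt and
$\mld_wW\ge\mld_xX$ for every point $w$ over $x$. The same holds for the
quotient $W_l$ of $W$ by the subgroup of order $l$ in $\CC^*$, since $W_l$ is
obtained in this way from $lD$.

The fixed point set $Z'$ of $\CC^*$ on $W$ is identified with the subset of $X$
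defined by the ideal $\sum_{m>0}\OO(mD)\OO(-mD)$. Hence $x\in Z'\subset Z$. Let
$l$ be a prime greater than the absolute values of the degrees of a set of
homogeneous generators of $\OO(W)$. Then $W\to W_l$ fails to be \'etale exactly
over the image of $Z'$. Statement (i) for $W_l$ gives
$2\mld_xX\le n+1+\dim_xZ'$. $\Box$

\begin{examples}
{\bf 1.} For $X=(\CC^c/\pm1)\times\CC^{n-c}$, $c\ge2$, one has $\mld_0X=n-c/2$
and $\dim Z=n-c$. So (i) is an equality.

\noindent{\bf 2.} The variety of $m\times m$ matrices of rank at most one,
$m\ge2$, has dimension $2m-1$. Its vertex is an isolated non-factorial
singularity with minimal log discrepancy $m$. So (ii) is an equality.
\end{examples}

\section{Singularities with large minimal log discrepancy}

\begin{theorem}\label{Thm4}
Let $x$ be a point of index $r\ge2$ on a normal $\QQ$-Gorenstein complex variety
$X$ of dimension $n$. Then
$$
\mld_xX\le n-2+\frac{\lceil r/2\rceil}r .
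$$
Moreover, a point of any index which is not klt satisfies $\mld_xX\le n-2$.
\end{theorem}

\begin{proof}
Suppose first that $x$ is klt. Let $Z\subset\Sing X$ be the set on which $K_X$
is not Cartier; one has $\dim Z\le n-2$. The index one cover $V\to X$ is the
normalization of $X$ in the field $\CC(X)(\rho^{1/r})$. It is cyclic of degree
$r$, it is \'etale outside $Z$, and it has a single point over $x$
\cite[5.19]{KM}. By (\ref{eq1}), continuation along the loop of an arc $\gamma$
multiplies $\rho^{1/r}$ by $\exp(-2\pi iA(\gamma))$.

Put $\theta=\lceil r/2\rceil/r$, so that $1/2\le\theta<1$. By
Lemma~\ref{Lemma7} there is an arc $\gamma$ with centre $x$ and
$A(\gamma)\equiv\theta\pmod\ZZ$. Its loop is not contractible in $X\setminus Z$.
Theorem~\ref{Thm2} gives arcs $\gamma^\pm$ with centre $x$ such that
$$
A(\gamma^\pm)\equiv\pm\theta\pmod\ZZ,\qquad A(\gamma^+)+A(\gamma^-)\le2n-2.
$$
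The inequalities $A(\gamma^+)\ge n-1+\theta$ and $A(\gamma^-)\ge n-\theta$ cannot
both hold. Therefore $A(\gamma^+)\le n-2+\theta$ or
$A(\gamma^-)\le n-1-\theta\le n-2+\theta$. This proves the klt case.

It remains to prove the last statement. We may assume that $X$ is log
canonical, since otherwise $\mld_xX=-\infty$. Let $g:X'\to X$ be a
$\QQ$-factorial dlt modification \cite[1.34--1.36]{K2}. Then $X'$ is klt and
$K_{X'}+B=g^*K_X$, where $B$ is the reduced exceptional divisor. Since $x$ is
not klt, a component $E$ of $B$ meets $g^{-1}(x)$. As $\dim g(E)\le n-2$, the
intersection contains a subvariety $T$ of positive dimension.

Let $V$ be the index one cover of $E$ near the generic point of $T$, and let
$T'\subset V$ be a component of the preimage of $T$. The variety $V$ is klt. For
a general point $y\in T'$, the least log discrepancy of a divisor with centre
$T'$ equals $\mld_yV-\dim T'$ \cite[Proposition~2.1]{Am}. By
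Corollary~\ref{Cor1} it is at most $n-1$. The pull-back of $E$ is a Cartier
divisor containing $T'$. So, with respect to the pull-back of $K_{X'}+B$, there
is a divisor with centre $T'$ and log discrepancy at most $n-2$. By
\cite[5.20]{KM} and its proof, the corresponding divisor over $X'$ has log
discrepancy at most $n-2$ for $(X',B)$, and hence for $X$. Its centre on $X$ is
$x$.
\end{proof}

\begin{corollary}\label{Cor2}
Let $x$ be a point of a normal $\QQ$-Gorenstein complex variety $X$ of dimension
$n\ge2$.

{\rm (i)} If $\mld_xX>n-4/3$, in particular if $\mld_xX=n-1$, then $X$ is
Gorenstein and canonical at $x$.

{\rm (ii)} If $n-3/2<\mld_xX<n$, then the index $r$ is odd and
$$
\mld_xX=n-\frac32+\frac1{2r}.
$$
Every odd $r\ge1$ occurs.
\end{corollary}

\begin{proof}
In both cases $x$ is klt by Theorem~\ref{Thm4}, and hence Cohen--Macaulay. The
bound of that theorem equals $n-3/2$ for even $r$ and $n-3/2+1/(2r)\le n-4/3$ for
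odd $r\ge3$. Under the assumption of (i) we get $r=1$, and a klt point of index
one is Gorenstein and canonical. The formula in (ii) follows because $\mld_xX$
is a multiple of $1/r$.

For $r=1$ the value is attained by the product of $\CC^{n-2}$ with a rational
double point. For odd $r\ge3$ take the product of $\CC^{n-2}$ with the cyclic
quotient singularity $\frac1r(1,-2)$. The $j$-th element of the group has age
$1-j/r$ for $0<j<r/2$ and age $2-j/r$ for $r/2<j<r$. So the surface has minimal
log discrepancy $(r+1)/(2r)$, as required.
\end{proof}

\begin{remarks}
{\bf 1.} For a terminal threefold point of index $r\ge2$ one has $Z=\{x\}$. Take
$\gamma$ with $A(\gamma)\equiv1/r$. Then $A(\gamma^+)+A(\gamma^-)\le3$ and both
terms exceed 1, so $\mld_xX=1+1/r$. This is Kawamata's theorem \cite{Ka}, obtained
here without the classification.\newline
{\bf 2.} We do not prove that a point with $\mld_xX=n$ is smooth, and we do not
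classify the Gorenstein points with $\mld_xX=n-1$. Theorem~\ref{Thm4} gives no
bound for the index when $n-2<\mld_xX\le n-3/2$.
\end{remarks}

\begin{thebibliography}{BCHM}

\bibitem[Am]{Am} F.~Ambro: On minimal log discrepancies. Math. Res. Lett.
{\bf 6} (1999), 573--580.

\bibitem[Ar]{Ar} M.~Artin: On the solutions of analytic equations. Invent. Math.
{\bf 5} (1968), 277--291.

\bibitem[BFQ]{BFQ} P.~Baum, W.~Fulton, G.~Quart: Lefschetz--Riemann--Roch for
singular varieties. Acta Math. {\bf 143} (1979), 193--211.

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~D.~Hacon, J.~McKernan: Existence of
minimal models for varieties of log general type. J. Amer. Math. Soc. {\bf 23}
(2010), 405--468.

\bibitem[DL]{DL} J.~Denef, F.~Loeser: Germs of arcs on singular algebraic
varieties and motivic integration. Invent. Math. {\bf 135} (1999), 201--232.

\bibitem[Dr]{Dr} V.~Drinfeld: On the Grinberg--Kazhdan formal arc theorem.
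arXiv:math/0203263.

\bibitem[EMY]{EMY} L.~Ein, M.~Musta\c t\u a, T.~Yasuda: Jet schemes, log
discrepancies and inversion of adjunction. Invent. Math. {\bf 153} (2003),
519--535.

\bibitem[FP]{FP} J.~Fern\'andez de Bobadilla, M.~Pe Pereira: The Nash problem for
surfaces. Ann. of Math. {\bf 176} (2012), 2003--2029.

\bibitem[GK]{GK} M.~Grinberg, D.~Kazhdan: Versal deformations of formal arcs.
Geom. Funct. Anal. {\bf 10} (2000), 543--555.

\bibitem[Gr]{Gr} A.~Grothendieck: Cohomologie locale des faisceaux coh\'erents et
th\'eor\`emes de Lefschetz locaux et globaux (SGA~2), Expos\'es X, XI.
North-Holland, 1968.

\bibitem[IK]{IK} S.~Ishii, J.~Koll\'ar: The Nash problem on arc families of
singularities. Duke Math. J. {\bf 120} (2003), 601--620.

\bibitem[JK]{JK} J.~M.~Johnson, J.~Koll\'ar: Arc spaces of $cA$-type
singularities. J. Singul. {\bf 7} (2013), 238--252.

\bibitem[Ka]{Ka} Y.~Kawamata: Appendix to V.~V.~Shokurov, 3-fold log flips.
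Russian Acad. Sci. Izv. Math. {\bf 40} (1993), 95--202.

\bibitem[K1]{K1} J.~Koll\'ar: Rational curves on algebraic varieties. Springer,
1996.

\bibitem[K2]{K2} J.~Koll\'ar: Singularities of the minimal model program.
Cambridge University Press, 2013.

\bibitem[KM]{KM} J.~Koll\'ar, S.~Mori: Birational geometry of algebraic varieties.
Cambridge University Press, 1998.

\bibitem[KN]{KN} J.~Koll\'ar, A.~N\'emethi: Holomorphic arcs on singularities.
Invent. Math. {\bf 200} (2015), 97--147.

\bibitem[La]{La} A.~Landi: Minimal log discrepancies are lower semicontinuous and
bounded. arXiv:2611.30971.

\bibitem[LX]{LX} C.~Li, C.~Xu: Stability of valuations and Koll\'ar components.
J. Eur. Math. Soc. {\bf 22} (2020), 2573--2627.

\bibitem[LZ]{LZ} C.~Li, Z.~Zhou: Minimal log discrepancy and orbifold curves.
Preprint, 2025.

\bibitem[Liu]{Liu} J.~Liu: Lower semicontinuity of minimal log discrepancies.
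Preprint, 2026.

\bibitem[Mo]{Mo} S.~Mori: Projective manifolds with ample tangent bundles. Ann. of
Math. {\bf 110} (1979), 593--606.

\bibitem[NS1]{NS1} Y.~Nakamura, K.~Shibata: Shokurov's index conjecture for
quotient singularities. arXiv:2209.04845.

\bibitem[NS2]{NS2} Y.~Nakamura, K.~Shibata: A non-klt counterexample to Shokurov's
index conjecture. arXiv:2608.28038.

\bibitem[Na]{Na} Y.~Namikawa: Deformation theory of singular symplectic $n$-folds.
Math. Ann. {\bf 319} (2001), 597--623.

\bibitem[Sh]{Sh} V.~V.~Shokurov: Problems about Fano varieties. In: Birational
geometry of algebraic varieties: open problems, Katata, 1988, 30--32.

\bibitem[To]{To} J.-C.~Tougeron: Id\'eaux de fonctions diff\'erentiables. Springer,
1972.

\bibitem[Xu]{Xu} Z.~Xu: Free rational curves on singular Fano varieties.
arXiv:2611.30137.

\end{thebibliography}

\end{document}
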